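\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Zero-Curvature Equations and Spectral Gaps]{Zero-Curvature Equations
and Spectral Gaps of Analytic Quasi-Periodic Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Lyapunov exponent of a discrete Schr\"odinger operator
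with an analytic one-frequency potential vanishes on the interior of the
spectrum, for every irrational frequency. Hence the spectrum is a Cantor
set whenever the exponent is positive. Without any assumption on the
exponent, every nonconstant potential of this type has infinitely many
gaps, and for a trigonometric polynomial of degree $d$ the closure of the
set of gap edges carries at least $1/d$ of the density of states. We also
show that a reflectionless discrete Schr\"odinger operator with $g$ gaps is
periodic, of period at most $2^g$.
\end{abstract}

\maketitle

\section{Introduction}

Let $v$ be a real-valued analytic function on $\T=\R/2\pi\Z$, let
$\omega/(2\pi)$ be irrational, and consider the operators
\begin{equation}
(H(x)u)(n)=u(n+1)+u(n-1)+v(x+n\omega)u(n) \label{1.1}
\end{equation}
in $\ell^2(\Z)$, with transfer matrix
\begin{equation}
A(z,x)=\begin{pmatrix} z-v(x)&-1\\ 1&0\end{pmatrix},\quad z\in\C.
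\label{1.2}
\end{equation}
The spectrum $\Sigma$ of $H(x)$ is independent of $x\in\T$ and has no
isolated points. Its gaps are the bounded components of
$\R\setminus\Sigma$. We denote the Lyapunov exponent by $L(z)$ and the
density of states measure by $\nu$. Our subject is the question of when
$\Sigma$ can contain an interval.

For $v=2\lambda\cos$, $\lambda\ne0$, the claim that it never does is the
Ten Martini Problem. It was solved by Avila and Jitomirskaya \cite{AJ},
following work of Puig \cite{Pu} and many others. Sinai \cite{Si} and Wang
and Zhang \cite{WZ} obtained Cantor spectrum for large cosine-like
potentials with Diophantine frequency, and generic results for small
potentials go back to Eliasson \cite{El}. For an arbitrary analytic $v$,
Goldstein and Schlag \cite{GS} proved by a multiscale analysis that the
spectrum is nowhere dense where $L>0$, for almost every frequency. With
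several frequencies this fails \cite{GSV}.

Avila's global theory \cite{Av} attaches an integer, the acceleration, to
each energy. Ge, Jitomirskaya, and You \cite{GJY} used it to prove Cantor
spectrum at all irrational frequencies for operators of so-called type~I.
Where $L>0$ on the spectrum, type~I means that the acceleration equals one.
Li, Xu, and Zhou have shown that the allowed gaps at such energies are
open; see \cite{LWWZ} for this and for recent work on gap collapse. To our
knowledge, the case of arbitrary acceleration and arbitrary irrational
frequency has remained open.

Where $L=0$, Kotani theory \cite{Sim} leads to reflectionless operators.
Reflectionless Jacobi matrices with finitely many gaps are quasi-periodic
and typically aperiodic. VandenBoom \cite{Va} studied which of them are
Schr\"odinger operators. He proved that these are atypical, and that they
are periodic if there are at most two gaps. This left open whether an
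aperiodic example with three or more gaps exists.

We prove the following statements, for every analytic $v$ and every
irrational $\omega/(2\pi)$.
\begin{itemize}
\item[(i)] $L$ vanishes on the interior of $\Sigma$ in $\R$
(Theorem \ref{t3.5}).
\item[(ii)] If $v$ is a trigonometric polynomial of degree $d\ge1$, the
boundary $\partial\Sigma$ of $\Sigma$ in $\R$ satisfies
$\nu(\partial\Sigma)\ge1/d$ (Theorem \ref{t3.7}).
\item[(iii)] If $v$ is not constant, $\Sigma$ has infinitely many gaps
(Theorem \ref{t4.3}).
\end{itemize}
Statement (i) settles the Ten Martini Problem for all analytic potentials
in the regime of positive exponents. It removes both the exceptional
frequencies of \cite{GS} and, in this regime, the type~I hypothesis of
\cite{GJY}. The theorem of \cite{AJ} is the case $d=1$ of (ii). For (iii)
we extend VandenBoom's periodicity theorem to any finite number of gaps
(Theorem \ref{t4.2}).

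Our starting point is the work of Geronimo, Gesztesy, and Holden \cite{GGH}
on the transfer matrices of Szeg\H o and Baxter. They postulate a solution,
polynomial in $z$, of the stationary zero-curvature equation, which for
\eqref{1.2} reads
\begin{equation}
A(z,x)M(x)-M(x+\omega)A(z,x)=0. \label{zc}
\end{equation}
The two eigenlines of $M$ then join to form one function on a hyperelliptic
curve, and the shift becomes a translation of its Jacobian. We use this
mechanism in the opposite direction. A single interval in $\Sigma$ forces a
two-sheeted continuation of a Green's function, and the continuation yields
a solution of \eqref{zc} on a larger set of complex phases $x$ than the
dynamics permits. When there are only finitely many gaps, the theta
function representation completes the argument.

The combination of Kotani theory with analytic continuation in energy and
phase comes from \cite{AJ}. Lemma \ref{l3.2} plays the role of the Kotani
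theory for the center of the Aubry dual cocycle in \cite{GJY}, although we
prove it by a variational argument and do not use duality. We rely on
\cite{Av} throughout.

Section \ref{s2} contains the basic facts on \eqref{zc} and the variational
argument. Section \ref{s3}, the main part of the paper, proves (i) and
(ii). Section \ref{s4} treats finite-gap potentials and proves (iii).
Appendix \ref{sA} states the results on cocycles and theta functions that
we quote.

\section{Zero-Curvature Equations and Green's Functions}\label{s2}

Throughout, $v$ and $\omega$ are as in \eqref{1.1}, and $v$ is holomorphic
for $|\Im x|<r$. We call $y=\Im x$ the height of $x$. As in Appendix
\ref{sA}, $L(z,y)$ is the Lyapunov exponent at height $y$, and $\cH$ is the
set of $(z,y)$ at which the cocycle is uniformly hyperbolic. For
$(z,\Im x)\in\cH$ we write $\cG(z,x;m,n)$ for the matrix elements of
$(H(x)-z)^{-1}$.

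On $\cH$, equation \eqref{zc} has a distinguished solution $M(z,x)$, equal
to $1$ on the unstable line and to $-1$ on the stable line. The usual
formula for $\cG$ in terms of the two decaying solutions gives
\begin{equation}
\operatorname{tr}M=0,\quad M^2=1,\quad M_{12}(z,x)=2\cG(z,x;0,0).
\label{2.1}
\end{equation}
On the spectrum the situation is different.

\begin{lemma}\label{l2.1}
Suppose $E\in\Sigma$ and $L(E)>0$. Then every continuous solution
$M\colon\T\to\C^{2\times2}$ of \eqref{zc} with $z=E$ is a constant multiple
of the identity.
\end{lemma}
\begin{proof}
The characteristic polynomial of $M(x)$ is invariant under
$x\mapsto x+\omega$ and hence constant. Let $c$ be one of its roots. The
set where $M(x)=c$ is closed and invariant, so it is $\T$ or empty.

If it is empty, $\ker(M(x)-c)$ is a continuous invariant line field. In a
continuous unitary frame adapted to this field, the cocycle is triangular,
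with diagonal entries of moduli $a(x)$ and $1/a(x)$. By unique ergodicity,
the Birkhoff averages of $\log a$ converge uniformly, and the limit is
$\pm L(E)\ne0$. The off-diagonal entry can therefore be removed by summing
a uniformly convergent series. Thus $(E,0)\in\cH$, contrary to
$E\in\Sigma$.
\end{proof}

To compare resolvents at different heights we use formal series. Let
$(Su)(n)=u(n+1)$, and let $Q$ be multiplication by $e^{i(x+n\omega)}$, so
that $SQ=e^{i\omega}QS$. We write
\begin{equation}
X=\sum_{j,n\in\Z}X_{j,n}Q^jS^n,\qquad \tau(X)=X_{0,0}.
\end{equation}
Two series are multiplied by means of the commutation relation, provided
each coefficient of the product is an absolutely convergent sum. We say
that $X$ converges at height $y$ if $\sum|X_{j,n}|e^{-jy}<\infty$. It then
defines bounded operators $X(x)$, $\Im x=y$, with matrix elements
\[
X(x;m,m+n)=\sum_jX_{j,n}e^{ij(x+m\omega)},
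\]
and $SX(x)=X(x+\omega)S$. At a common height of convergence, products of
series are products of operators.

The series $H=S+S^{-1}+v$ converges for $|y|<r$. If $(z,y)\in\cH$ for all
$y$ in some interval, then by Theorem \ref{tA.1}\,(d) the resolvent is
given at all these heights by a single convergent series. Different
intervals will in general give different series. For $z\notin\Sigma$ we
denote by $G(z)$ the one belonging to height $0$. Thus
\begin{equation}
\tau(G(z))=\int\frac{d\nu(E)}{E-z},\qquad
|G_{j,n}(z)|\le\frac1{\operatorname{dist}(z,\Sigma)}. \label{2.3}
\end{equation}

At any fixed height, the convergent series generate a $C^*$-algebra of
operator families. On it, $\tau$ is the tracial state obtained by averaging
$X(x;0,0)$ over $\Re x$. We use the logarithm of the Fuglede--Kadison
determinant,
\[
\ell_y(X)=\lim_{\varepsilon\downarrow0}\tfrac12
\tau\big(\log(X^*X+\varepsilon)\big)\in[-\infty,\infty),
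\]
computed in the algebra at height $y$. The Thouless formula says that
$\ell_0(H-z)=L(z)$. Along a $C^1$ path $X_s$ of invertible elements, the
trace property gives
\begin{equation}
\frac{d}{ds}\ell_y(X_s)=\Re\tau\Big(X_s^{-1}\frac{dX_s}{ds}\Big).
\label{2.4}
\end{equation}
The next lemma is a case of Brown's subharmonicity theorem \cite{Br}.

\begin{lemma}\label{l2.2}
Suppose $X$ converges for $|y|<r$ and is invertible at one of these
heights. Then $y\mapsto\ell_y(X)$ is finite and convex on $(-r,r)$.
\end{lemma}
\begin{proof}
The elements $Y(\zeta)=X(\,\cdot+\zeta)$ of the algebra at height $0$
depend holomorphically on $\zeta$, and
\[
\partial_\zeta\partial_{\bar\zeta}\,\tau\big(\log(Y^*Y+\varepsilon)\big)
=\varepsilon\,\tau\big((Y^*Y+\varepsilon)^{-1}(Y')^*
(YY^*+\varepsilon)^{-1}Y'\big)\ge0.
\]
The function being differentiated does not depend on $\Re\zeta$, so it is
convex in $\Im\zeta$. A decreasing limit of convex functions on an open
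interval is finite and convex as soon as it is finite at one point.
\end{proof}

The following lemma produces two-sheeted continuations.

\begin{lemma}\label{l2.3}
Let $\cD$ be an open disk with real center, $I=\cD\cap\R$, and let $W$ be a
finite series which is self-adjoint at height $0$. Suppose
\begin{equation}
\ell_0(H+sW-E)\ge\ell_0(H-E)+\phi(E,s),\quad E\in I,\ -s_0<s<s_0,
\label{2.5}
\end{equation}
where $\phi$ is $C^1$ and $\phi(E,0)=0$. Moreover, assume
$2\partial_s\phi(E,0)=F(E)$ with $F$ holomorphic in $\cD$. Then
\begin{equation}
\sgn(\Im z)\big[2\tau(G(z)W)-F(z)\big],\quad z\in\cD\setminus\R,
\label{2.6}
\end{equation}
extends holomorphically to $\cD$.
\end{lemma}
\begin{proof}
Let $0\le\chi\in C_c^\infty(I)$ and $f(t)=\int\chi(E)\log|t-E|\,dE$, a
smooth function on $\R$. By the spectral theorem and \eqref{2.5},
\[
s\mapsto\tau(f(H+sW))-\int\chi(E)\phi(E,s)\,dE
\]
has a minimum at $s=0$. The first term is $C^1$ in $s$, with derivative
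$\tau(f'(H+sW)W)$. Indeed, this follows from the trace property when $f$ is
a polynomial, and then in general by approximation in $C^1$ on a compact
interval. Hence $2\tau(f'(H)W)=\int\chi F\,dE$. As $\delta\downarrow0$,
\[
\int\chi(E)\Big(\frac1{t-E-i\delta}+\frac1{t-E+i\delta}\Big)dE
\longrightarrow 2f'(t)
\]
uniformly in $t$. Therefore
$\tau(G(E+i\delta)W)+\tau(G(E-i\delta)W)\to F(E)$ as distributions on $I$.

This says that the upper and lower boundary values of \eqref{2.6} agree.
Since \eqref{2.6} is locally $O(1/|\Im z|)$, it extends holomorphically
across $I$ (see \cite[Sect.\ 3.1]{Ho}).
\end{proof}

\section{Intervals in the Spectrum}\label{s3}

In Lemmas \ref{l3.1}--\ref{l3.4} we assume, with a view to a contradiction,
that
\begin{equation}
\text{$\Sigma$ contains a nonempty open interval $I_0$ on which $L>0$.}
\label{3.1}
\end{equation}

\begin{lemma}\label{l3.1}
Suppose \eqref{3.1}. Then there are an integer $k\ge1$, a number
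$b\in(0,r/3)$, and an open disk $\cD$ with real center and
$I=\cD\cap\R\subset I_0$, such that
\[
(z,y)\in\cH\quad\text{and}\quad\partial_yL(z,y)=k\sgn(y)
\]
in each of the following two cases:
\begin{equation}
z\in\overline\cD,\ \ b\le|y|\le2b;\qquad\quad z\in I,\ \ 0<|y|\le2b.
\label{3.2}
\end{equation}
\end{lemma}
\begin{proof}
For $E\in I_0$, let $k(E)$ be the right derivative at $0$ of the even
convex function $L(E,\cdot)$. By Theorem \ref{tA.1}\,(a),\,(b), it is a
positive integer. Let $k$ be its minimum on $I_0$, attained at $E_0$, and
choose $b$ so that $L(E_0,\cdot)$ is affine on $[0,3b]$. Then
$(E_0,y)\in\cH$ for $0<|y|<3b$. Since $\cH$ is open and $\partial_yL$ is
locally constant on it, the first case holds for a small disk $\cD$ about
$E_0$.

For $E\in I$, the slope of $L(E,\cdot)$ is at least $k$ at $0+$ and equals
$k$ at $2b$. So it equals $k$ on $(0,2b]$, and Theorem \ref{tA.1}\,(b)
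gives the second case.
\end{proof}

For $z\in\cD$, let $G^\pm(z)$ be the series of the resolvent at the heights
$b\le\pm y\le2b$. Their coefficients are holomorphic in $\cD$. For
$z\in I$, they represent the resolvent at all heights $0<\pm y\le2b$. We
introduce
\begin{equation}
K(z)=\sgn(\Im z)\big(2G(z)-G^+(z)-G^-(z)\big),\quad
z\in\cD\setminus\R. \label{3.3}
\end{equation}
Each of $G$, $G^+$, $G^-$ is a two-sided inverse of $H-z$. Moreover,
\eqref{A.2} and \eqref{A.3} give
\begin{equation}
\tau(G(z)\,iv')=0,\qquad\tau(G^\pm(z)\,iv')=\pm k. \label{3.4}
\end{equation}
Consequently,
\begin{equation}
(H-z)K(z)=K(z)(H-z)=0,\qquad\tau(K(z)\,iv')=0. \label{3.5}
\end{equation}

\begin{lemma}\label{l3.2}
Suppose \eqref{3.1}. Then every coefficient $K_{j,n}$ extends
holomorphically to $\cD$.
\end{lemma}
\begin{proof}
Let $W$ be a finite series, self-adjoint at height $0$, and put
$X_s=H+sW-E$ for $E\in I$ and real $s$. By compactness there is $s_0>0$,
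independent of $E$, such that $X_s$ is invertible at the heights
$y\in[b,2b]$ for $|s|<s_0$. By \eqref{2.4},
\[
\phi(E,s):=\ell_y(X_s)-\ell_y(X_0)
=\int_0^s\Re\tau(X_\sigma^{-1}W)\,d\sigma,\quad y\in[b,2b].
\]
This does not depend on $y$, because $(X_\sigma^{-1}W)(x;0,0)$ is
holomorphic and periodic in $x$.

Next we apply \eqref{2.4} to a change of height. By \eqref{3.2} and
\eqref{3.4}, $\ell_y(X_0)$ has slope $k$ on $(0,2b]$. It is continuous at
$0$ by Lemma \ref{l2.2}, so $\ell_0(X_0)=\ell_b(X_0)-kb$. The convex
function $\ell_y(X_s)$ also has slope $k$ on $[b,2b]$, and hence
\[
\ell_0(X_s)\ge\ell_b(X_s)-kb=\ell_0(X_0)+\phi(E,s).
\]
This is \eqref{2.5}. Since $H(\bar x)=H(x)^*$ and $W(\bar x)=W(x)^*$,
\[
2\partial_s\phi(E,0)=2\Re\tau(G^+(E)W)
=\tau\big((G^+(E)+G^-(E))W\big).
\]
Lemma \ref{l2.3} now shows that $\tau(K(z)W)$ extends holomorphically to
$\cD$. Finally, $K_{j,n}=\tau(KS^{-n}Q^{-j})$, and $S^{-n}Q^{-j}$ is a
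complex linear combination of two self-adjoint finite series.
\end{proof}

The continuation makes $K$ decay in $n$ faster than solutions of the
eigenvalue equation can grow.

\begin{lemma}\label{l3.3}
Suppose \eqref{3.1} and let $E\in I$. Then \eqref{3.5} holds at $z=E$, and
there are $\lambda>L(E)$ and $C$ such that
\begin{equation}
|K_{j,n}(E)|\le Ce^{b|j|-\lambda|n|},\quad j,n\in\Z. \label{3.6}
\end{equation}
\end{lemma}
\begin{proof}
Put $q_n(z)=\sup_je^{-b|j|}|K_{j,n}(z)|$. We estimate Fourier coefficients
by suprema at the heights $0$ and $\pm b$. Since $L(z,\pm b)\ge L(z)$ by
\eqref{A.3}, we obtain from \eqref{2.3} and \eqref{A.1} that
\begin{equation}
q_n(z)\le\frac C{|\Im z|},\qquad
\limsup_{|n|\to\infty}\frac{\log q_n(z)}{|n|}\le-L(z),\qquad
z\in\cD\setminus\R, \label{3.7}
\end{equation}
with $C$ independent of $n$. Each $\log|K_{j,n}|$ is subharmonic in $\cD$
by Lemma \ref{l3.2}. Thus, for every closed disk in $\cD$ with center $z$
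and radius $\rho$,
\begin{equation}
\log q_n(z)\le\frac1{2\pi}\int_0^{2\pi}\log q_n(z+\rho e^{it})\,dt.
\label{3.8}
\end{equation}
The means of $\log(1/|\Im z|)$ over circles of a fixed radius are bounded
above. Hence the $q_n$ are locally uniformly bounded in $\cD$. The Fourier
coefficients of $v$ and $v'$ are $O(e^{-3b|j|})$, so \eqref{3.5} extends to
$I$ by dominated convergence.

Now take $z=E$ in \eqref{3.8}. Fatou's lemma, \eqref{3.7}, and the Thouless
formula yield
\[
\limsup_{|n|\to\infty}\frac{\log q_n(E)}{|n|}
\le-\int\log\max(\rho,|E-E'|)\,d\nu(E')<-L(E).
\]
The last inequality is strict because $E$ lies in the support of $\nu$.
\end{proof}

We can now construct a solution of the zero-curvature equation.

\begin{lemma}\label{l3.4}
Suppose \eqref{3.1} and let $E\in I$. Then $K(E)=c\,(G^+(E)-G^-(E))$ for
some $c\in\C$.
\end{lemma}
\begin{proof}
We suppress $E$ and write $h=H-E$. Decompose $K=K^+-K^-$, where $K^+$
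consists of the terms with $j\ge0$. After decreasing $\lambda$ in
\eqref{3.6} slightly, while keeping $\lambda>L(E)$, the submultiplicative
norms
\[
\|X\|_y=\sum_{j,n}|X_{j,n}|e^{-jy+\lambda|n|}
\]
satisfy $\|K^\pm\|_{\pm2b}<\infty$. By \eqref{3.5} we may define
\[
J=K^+h=K^-h,\qquad\tilde J=hK^+=hK^-.
\]
The two expressions show that $\|J\|_y$ and $\|\tilde J\|_y$ are finite for
$y=2b$ and for $y=-2b$, and hence for all $|y|\le2b$. Computing at the
heights $\pm2b$ gives the identities of series
\begin{equation}
hJ=\tilde Jh,\qquad JG^\pm=K^\pm. \label{3.9}
\end{equation}

Series with $\|X\|_y<\infty$ act boundedly, and multiplicatively, on the
space $\mathcal X$ of sequences with $\sup_n|u(n)|e^{-\lambda|n|}<\infty$.
Choose $b'\in(0,b)$ with $L(E,\pm b')<\lambda$. By Theorem
\ref{tA.1}\,(c) and the maximum principle, the $n$-step transfer matrices
are $O(e^{\lambda|n|})$, uniformly for $|\Im x|\le b'$. For these $x$, all
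solutions of $h(x)u=0$ therefore lie in $\mathcal X$. By \eqref{3.9},
$J(x)$ maps the two-dimensional space of solutions into itself.

Let $M(x)$ be the matrix of this map in the coordinates $(u(0),u(-1))$. It
is holomorphic and periodic for $|\Im x|<b'$, and it solves \eqref{zc}
because $SJ(x)=J(x+\omega)S$. By Lemma \ref{l2.1} and the identity theorem,
$M$ equals a constant scalar $c$. Thus $J(x)-c$ annihilates every solution
of $h(x)u=0$.

Fix $m\in\Z$, and let $R(x)$ be the sequence which vanishes for $n\le m$
and satisfies $h(x)R(x)=\delta_m$. Its entries are holomorphic and periodic
in $x$, and it is bounded in $\mathcal X$ for $|\Im x|\le b'$. For
$0<\pm\Im x<b'$, the difference $G^\pm(x)\delta_m-R(x)$ solves the
homogeneous equation. Hence
\[
\big((J-c)G^\pm\big)(x;0,m)=\big((J(x)-c)R(x)\big)(0).
\]
The right-hand side is holomorphic and periodic in the whole strip
$|\Im x|<b'$, so its Fourier coefficients above and below the real axis
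coincide. As $m$ is arbitrary, $(J-c)G^+=(J-c)G^-$ as series. By
\eqref{3.9}, $K=JG^+-JG^-=c\,(G^+-G^-)$.
\end{proof}

\begin{theorem}\label{t3.5}
Suppose $v\colon\T\to\R$ is analytic and $\omega/(2\pi)$ is irrational.
Then $L$ vanishes on every open interval contained in $\Sigma$.
\end{theorem}
\begin{proof}
Otherwise \eqref{3.1} holds, since $L$ is continuous. Let $E\in I$ and
apply $\tau(\,\cdot\,iv')$ to the identity of Lemma \ref{l3.4}. By
\eqref{3.4} and \eqref{3.5} we get $0=2kc$. Thus $K(E)=0$ for all $E\in I$,
and $K_{0,0}$ vanishes identically in $\cD$. By \eqref{2.3} and
\eqref{3.3},
\[
\int\frac{d\nu(E)}{E-z}=\tfrac12\tau\big(G^+(z)+G^-(z)\big),\quad
z\in\cD\setminus\R.
\]
The right-hand side is holomorphic in $\cD$, so $\nu(I)=0$. This is
impossible, because $I\subset\Sigma=\operatorname{supp}\nu$.
\end{proof}

\begin{corollary}\label{c3.6}
Under the hypotheses of Theorem \ref{t3.5}, $\Sigma$ is a Cantor set if
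$L>0$ on $\Sigma$. In particular, for each nonconstant analytic $v$ there
is $\kappa_0$ such that the potential $\kappa v$ has Cantor spectrum for
all $\kappa>\kappa_0$ and all irrational $\omega/(2\pi)$.
\end{corollary}
\begin{proof}
The compact set $\Sigma$ has no isolated points, and it has empty interior
by Theorem \ref{t3.5}. Sorets and Spencer \cite{SS} proved that the
exponent of $\kappa v$ is positive at all energies once $\kappa$ exceeds a
constant depending only on $v$.
\end{proof}

Next we turn to intervals on which $L=0$.

\begin{theorem}\label{t3.7}
Suppose $v$ is a real trigonometric polynomial of degree $d\ge1$ and
$\omega/(2\pi)$ is irrational. Then $\nu(\partial\Sigma)\ge1/d$.
\end{theorem}
\begin{proof}
As $y\to\infty$, we have $|v(x+iy)|\to\infty$ uniformly in $x\in\T$, and so
$L(z,y)\to\infty$ locally uniformly in $z$. Hence
\[
\beta(z)=\max\{y\ge0\mid L(z,y)=L(z)\},\quad z\in\C,
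\]
is locally bounded and upper semicontinuous. Since $L(z,y)\ge L(z)$ and the
slopes of $L(z,\cdot)$ are integers,
\begin{equation}
L(z)-\beta(z)=\inf_{y\in\R}\big(L(z,y)-y\big). \label{3.10}
\end{equation}
Thus $\beta$ is also lower semicontinuous, and hence continuous.

Kiselman's minimum principle \cite{Ki} states that the infimum over $\zeta$
of a plurisubharmonic function of $(z,\zeta)\in\C^2$ which is independent
of $\Re\zeta$ is subharmonic in $z$. Applied to \eqref{3.10}, it shows that
$\Delta\beta$ is a signed measure and that
\begin{equation}
\Delta\beta\le\Delta L=2\pi\nu. \label{3.11}
\end{equation}
If $|z-v(x)|>2$ for $0\le\Im x\le y$, the cocycle is uniformly hyperbolic
at all these heights. Its slope is then zero there, and $\beta(z)\ge y$.
Therefore
\begin{equation}
\beta(z)\ge d^{-1}\log|z|-C\quad\text{for large $|z|$}. \label{3.12}
\end{equation}

We claim that
\begin{equation}
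\limsup_{j\to+\infty}j^{-1}\log|G_{-j,0}(z)|=-\beta(z),\quad
z\notin\Sigma. \label{3.13}
\end{equation}
The inequality $\le$ holds because $(z,y)\in\cH$ for $0\le y<\beta(z)$.
Suppose it is strict. By \eqref{2.1}, the entry $M_{12}$ of the
distinguished solution then continues holomorphically to
$0\le\Im x<\beta'$ for some $\beta'>\beta(z)$. Equations \eqref{zc} and
\eqref{2.1} give
\begin{gather*}
M_{21}(x)=-M_{12}(x-\omega),\qquad M_{11}^2=1-M_{12}M_{21},\\
2(z-v(x))M_{11}(x)=M_{12}(x+\omega)-M_{12}(x-\omega)
-(z-v(x))^2M_{12}(x).
\end{gather*}
So $M_{11}$ continues meromorphically and has a holomorphic square. Hence
all of $M$ continues holomorphically.

The eigenline of $M$ for the eigenvalue $1$ is then an invariant
holomorphic line bundle over an annulus. It has a nonvanishing holomorphic
section $e$, and $A(z,x)e(x)=\mu(x)e(x+\omega)$ with $\mu$ holomorphic and
free of zeros. The mean of $\log|\mu|$ at height $y$ is affine in $y$, and
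its absolute value is $L(z,y)$. It is constant for small $y$, and hence for
all $0\le y<\beta'$. This contradicts the definition of $\beta(z)$ and
proves \eqref{3.13}.

Next we show that $\beta$ is superharmonic on $\C\setminus\partial\Sigma$.
Let $\cD$ be an open disk which either misses $\Sigma$, or has real center
and satisfies $\cD\cap\R\subset\Sigma$. In the second case, let $W$ be
multiplication by a real trigonometric polynomial. Then $\ell_0(H+sW-E)$ is
a Lyapunov exponent and hence nonnegative, whereas $\ell_0(H-E)=0$ on
$\cD\cap\R$ by Theorem \ref{t3.5}. So Lemma \ref{l2.3} applies with
$\phi=0$.

In both cases, $|G_{-j,0}|$ therefore agrees on $\cD\setminus\Sigma$ with
the modulus of a function holomorphic in $\cD$. We argue as in Lemma
\ref{l3.3}, using \eqref{2.3}, \eqref{3.13}, and Fatou's lemma. It follows
that $\beta(z)$ is at least the mean of $\beta$ over any circle in $\cD$
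with center $z\notin\Sigma$. By continuity, the same holds for all centers.

Combining this with \eqref{3.11}, we find
$\Delta\beta\le2\pi\nu|_{\partial\Sigma}$. Thus
\[
\beta(z)-\int_{\partial\Sigma}\log|z-E|\,d\nu(E)
\]
is superharmonic in $\C$, and its means over the circles $|z|=R$ do not
increase with $R$. Letting $R\to\infty$ and using \eqref{3.12} gives
$1/d\le\nu(\partial\Sigma)$.
\end{proof}

\begin{remark}
For $d=1$, the interior of $\Sigma$ has $\nu$-measure zero and is therefore
empty. This recovers \cite{AJ} without any arithmetic case distinction. For
$d\ge2$ we do not know whether $1/d$ is optimal, and our argument does not
exclude intervals on which $L=0$.
\end{remark}

\section{Theta Functions and Finite-Gap Potentials}\label{s4}

We now consider spectra with finitely many gaps. The notation for theta
functions is that of Appendix \ref{sA}. By \eqref{A.4}, the fact that the
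off-diagonal coefficients of a Schr\"odinger operator are constant leads to
the following situation.

\begin{lemma}\label{l4.1}
Let $\xi,\eta\in\C^g$ and $c\in\C\setminus\{0\}$. Suppose that
$t_n=\theta(\xi+n\eta)$ satisfies
\begin{equation}
t_n\ne0,\qquad t_{n+1}t_{n-1}=c\,t_n^2,\qquad n\in\Z. \label{4.1}
\end{equation}
Then $\eta$ has finite order $p\le2^g$ in $\mathcal J=\C^g/(\Z^g+B\Z^g)$.
\end{lemma}
\begin{proof}
Let $Y$ be the Zariski closure of $\Z\eta$, an algebraic subgroup of
$\mathcal J$. The two sides of
\begin{equation}
\theta(w+\eta)\theta(w-\eta)=c\,\theta(w)^2 \label{4.2}
\end{equation}
are sections of the same line bundle. They agree on $\xi+\Z\eta$ and hence
on $\xi+Y$.

Suppose $\theta(w)=0$ for some $w\in\xi+Y$. Then \eqref{4.2} at the points
$w\pm\eta$ gives $\theta(w\pm\eta)=0$. By induction, $\theta$ vanishes on
$w+\Z\eta$, and hence on $w+Y=\xi+Y$. This contradicts $t_0\ne0$. So the
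projective variety $\xi+Y$ misses the ample divisor $\{\theta=0\}$ and is
finite. Thus $\eta$ has finite order $p$.

To bound $p$, we sort the terms in a product of two theta series by the
parity of the sum of their indices. This gives the classical addition
formula
\begin{gather}
\theta(a+a')\theta(a-a')=\sum_{\epsilon\in\{0,1\}^g}
\Theta_\epsilon(a)\Theta_\epsilon(a'), \label{4.3}\\
\Theta_\epsilon(a)=\sum_{s\in\epsilon+2\Z^g}
\exp\big(\tfrac12\pi i\,s\cdot Bs+2\pi i\,s\cdot a\big).\notag
\end{gather}
For $w\in\C^g$ put $f_w(n)=\theta(w+n\eta)/t_n$. By \eqref{4.1},
$t_{n+m}t_{n-m}=c^{m^2}t_n^2$, and hence
\[
f_w(n+m)=c^{-m^2}t_n^{-2}\,\theta(w+(n+m)\eta)\,\theta(\xi+(n-m)\eta).
\]
Apply \eqref{4.3} with $a=\frac12(w+\xi)+n\eta$ and
$a'=\frac12(w-\xi)+m\eta$. It shows that the Hankel matrix
$(f_w(n+m))_{n,m\in\Z}$ has rank at most $2^g$ for every $w$.

It remains to find $w$ for which this rank is $p$. Write
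$p\eta=\alpha'+B\alpha$ with $\alpha,\alpha'\in\Z^g$. By the
quasi-periodicity of $\theta$, the sequence
\[
\tilde f_w(n)=e^{2\pi in\alpha\cdot(w-\xi)/p}f_w(n)
\]
has period $p$. Its Hankel matrix has the same rank as that of $f_w$, and
this rank is the number of nonzero discrete Fourier coefficients of
$\tilde f_w$.

Under $w\mapsto w+l'+Bl$, where $l,l'\in\Z^g$, the meromorphic function
$\tilde f_w(n)/\theta(w)$ is multiplied by
$\exp(2\pi in(\alpha\cdot l'-\alpha'\cdot l)/p)$. For $n=0,\dots,p-1$ these
characters of the lattice are distinct, since $p$ is the exact order of
$\eta$. So the $p$ entire functions $w\mapsto\tilde f_w(n)$ are linearly
independent. No discrete Fourier coefficient of $\tilde f_w$ can therefore
vanish identically in $w$, and for generic $w$ all $p$ of them are nonzero.
\end{proof}

\begin{theorem}\label{t4.2}
Let $V\colon\Z\to\R$ be bounded. Suppose the spectrum of $S+S^{-1}+V$
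consists of $g+1$ disjoint nondegenerate compact intervals, and assume the
operator is reflectionless. Then $V$ is periodic, of period at most $2^g$.
\end{theorem}
\begin{proof}
We use Theorem \ref{tA.2}, which contains the case $g=0$. For $g\ge1$,
\eqref{A.4} and Lemma \ref{l4.1} show that $\eta$ has order $p\le2^g$. The
function of $w$ in \eqref{A.5} is invariant under the period lattice. Hence
$V(n+p)=V(n)$.
\end{proof}

\begin{theorem}\label{t4.3}
Suppose $v\colon\T\to\R$ is analytic and nonconstant, and $\omega/(2\pi)$
is irrational. Then $\Sigma$ has infinitely many gaps.
\end{theorem}
\begin{proof}
Otherwise $\Sigma$, having no isolated points, is a finite union of
nondegenerate intervals. By Theorem \ref{t3.5} and continuity, $L=0$ on
$\Sigma$. By Theorem \ref{tA.1}\,(e), $H(x)$ is reflectionless for some
$x\in\T$. Theorem \ref{t4.2} gives $p\ge1$ such that
$v(\,\cdot+p\omega)=v$ on the dense set $x+\Z\omega$, and hence on $\T$.
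Since $p\omega/(2\pi)$ is irrational, $v$ is constant.
\end{proof}

We close with the smallest cases of Theorem \ref{t4.2}.

\begin{example}
Let $\kappa\ne0$ be real. The potential $(-1)^n\kappa$ has period $2$ and
one gap. The potential of period $4$ with values $(0,\kappa,0,-\kappa)$ has
discriminant
\[
D(E)=E^4-(4+\kappa^2)E^2+2.
\]
The only multiple zero of $D^2-4$ is $E=0$, so there are two gaps. Periodic
operators are reflectionless, and thus the bound $2^g$ is attained for
$g\le2$. We do not claim that it is attained for larger $g$.
\end{example}

\appendix
\section{Analytic Cocycles and Theta Function Formulas}\label{sA}

Let $A_n(z,x)$, $n\in\Z$, be the matrix which maps $(u(0),u(-1))$ to
$(u(n),u(n-1))$ for solutions of $H(x)u=zu$. For $z\in\C$ and $|y|<r$ put
\[
L(z,y)=\lim_{n\to\infty}\frac1n\int_\T\log\|A_n(z,x+iy)\|\,
\frac{dx}{2\pi},\qquad L(z)=L(z,0).
\]
We recall that $\operatorname{supp}\nu=\Sigma$, and that the Thouless
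formula reads $L(z)=\int\log|z-E|\,d\nu(E)$. We write $(z,y)\in\cH$ if at
height $y$ there is a continuous invariant splitting of $\C^2$ into a
uniformly contracted (stable) line and a uniformly expanded (unstable)
line. A self-adjoint Jacobi matrix is called reflectionless if all its
diagonal Green's functions have purely imaginary boundary values almost
everywhere on its spectrum.

\begin{theorem}\label{tA.1}
Suppose $v$ and $\omega$ are as in Section \ref{s2}.

\noindent{\rm(a)} $L(z,y)$ is continuous \cite{BJ}, \cite{JKS}, and
$L(z,\Im\zeta)$ is plurisubharmonic in $(z,\zeta)$. The function
$L(z,\cdot)$ is convex and piecewise affine with integer slopes \cite{Av}.
It is even if $z$ is real.

\noindent{\rm(b)} $(z,y)\in\cH$ if and only if $L(z,y)>0$ and $L(z,\cdot)$
is affine near $y$ \cite{Av}. The set $\cH$ is open, and $(z,0)\in\cH$ if
and only if $z\notin\Sigma$ \cite{Jo}.

\noindent{\rm(c)}
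$\limsup_{|n|\to\infty}|n|^{-1}\log\sup_{x\in\T}\|A_n(z,x+iy)\|\le L(z,y)$
\cite{Fu}.

\noindent{\rm(d)} For $(z,\Im x)\in\cH$, the operator $H(x)-z$ is
invertible. Its inverse and the two invariant lines are holomorphic in
$(z,x)$. On $\cH$ one has
\begin{gather}
\limsup_{|n|\to\infty}\frac1{|n|}\log\sup_{x\in\T}|\cG(z,x+iy;0,n)|
\le-L(z,y), \label{A.1}\\
\partial_yL(z,y)=\int_\T\cG(z,x+iy;0,0)\,iv'(x+iy)\,\frac{dx}{2\pi}.
\label{A.2}
\end{gather}

\noindent{\rm(e)} If $L=0$ on $\Sigma$, then $H(x)$ is reflectionless for
almost every $x\in\T$ \cite{Sim}.
\end{theorem}

Estimate \eqref{A.1} follows from unique ergodicity, applied on the two
invariant lines. For \eqref{A.2} we use the formula in \cite{Av} for the
derivative of the exponent at a uniformly hyperbolic cocycle. That
derivative is the mean of $\Re\operatorname{tr}(\Pi A^{-1}\dot A)$, where
$\Pi=(1+M)/2$ is the projection onto the unstable line along the stable
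one. For a variation $\dot v$ of the potential, the trace equals
$\cG(z,x;0,0)\dot v(x)$ by \eqref{2.1}. The choices $\dot v=iv'$ and
$\dot v=v'$ give the real and imaginary parts of \eqref{A.2}.

By \eqref{A.2}, the integer $\partial_yL$ is locally constant on $\cH$. The
set $\C\setminus\Sigma$ is connected, and $\cG\to0$ as $z\to\infty$.
Together with convexity and continuity, this gives
\begin{equation}
\partial_yL(z,0)=0\ \text{ for $z\notin\Sigma$},\qquad
L(z,y)\ge L(z)\ \text{ for all $z$ and $y$}. \label{A.3}
\end{equation}

Finally, let $B$ be a symmetric $g\times g$ matrix with $\Im B>0$, and let
\[
\theta(w)=\sum_{l\in\Z^g}\exp(\pi i\,l\cdot Bl+2\pi i\,l\cdot w),\quad
w\in\C^g.
\]
Then $\theta(w+l'+Bl)=\exp(-\pi i\,l\cdot Bl-2\pi i\,l\cdot w)\theta(w)$
for $l,l'\in\Z^g$. The zeros of $\theta$ form an ample divisor on the
abelian variety $\C^g/(\Z^g+B\Z^g)$. The following result is the
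counterpart for Jacobi matrices of the theta function formulas of
\cite{GGH}; see \cite{BGHT} and \cite[Chs.\ 8, 9]{Te}.

\begin{theorem}\label{tA.2}
Consider a reflectionless Jacobi matrix on $\Z$ with off-diagonal entries
$a(n)>0$ and diagonal entries $V(n)$, whose spectrum consists of $g+1$
disjoint nondegenerate compact intervals. If $g=0$, then $a$ and $V$ are
constant. If $g\ge1$, let $B$ be the period matrix of the hyperelliptic
curve branched at the endpoints of the intervals. Then there are
$\xi,\eta,\gamma\in\C^g$ and constants $c_0\ne0$ and $c_1$ such that, for
all $n\in\Z$, $\theta(\xi+n\eta)\ne0$ and
\begin{align}
a(n)^2&=c_0\,\frac{\theta(\xi+(n+1)\eta)\,\theta(\xi+(n-1)\eta)}
{\theta(\xi+n\eta)^2}, \label{A.4}\\
V(n)&=c_1+\gamma\cdot\nabla_w\log\frac{\theta(w)}{\theta(w-\eta)}
\bigg|_{w=\xi+n\eta}. \label{A.5}
\end{align}
\end{theorem}

\end{document}
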